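# Automorphic orbits of compressed words and the conjugacy problem for fully irreducible automorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F_n$ be a free group of fixed finite rank. We prove that one can decide in polynomial time whether two tuples of words, given by straight-line programs, lie in the same orbit of $\operatorname{Aut}F_n$. We also prove that conjugate fully irreducible elements of $\operatorname{Out}F_n$ have a conjugator of polynomially bounded norm. From these results we deduce that the conjugacy problem for fully irreducible elements is solvable in time polynomial in their word length in $\operatorname{Out}F_n$.

## 1. Introduction

Let $F=F_n$ be the free group with basis $x_1,\dots,x_n$, where $n\ge2$ is fixed. The letter $C$ stands for a positive constant that depends only on $n$ and may change from one occurrence to the next.

A word is *compressed* if it is given by a straight-line program, that is, by a list of rules $Z=Z'Z''$ in which $Z',Z''$ are letters, earlier variables, or formal inverses of these. An automorphism is compressed if the images of the $x_i$ are. A product of $m$ Whitehead automorphisms needs only $O(m)$ rules, although it may send a letter to a word of exponential length.

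For $\phi\in\operatorname{Out}F$, let $\|\phi\|$ be the least value of $\max_i|\Phi(x_i)|$ over all representatives $\Phi$ of $\phi$. We call $\phi$ *fully irreducible* if no positive power of it preserves the conjugacy class of a nontrivial proper free factor.

We solve the following two orbit problems.

**Problem.** *Decide, in time polynomial in the compressed size of the input, (a) whether two words lie in the same orbit of $\operatorname{Aut}F$, and (b) whether two fully irreducible elements of $\operatorname{Out}F$ are conjugate.*

Whitehead [30] showed that (a) is decidable. His algorithm lists the $N(u)$ cyclic words of minimum length in the orbit of a minimal word $u$. Myasnikov–Shpilrain [23] and Khan [16] bounded $N(u)$ polynomially for $n=2$. Lee [18] proved $N(u)=O(|u|^{2n-3})$ when the letters of $u$ occur with distinct frequencies, and showed that this exponent is attained. The survey [29] lists the complexity for $n\ge3$ as open even for uncompressed words.

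For compressed words no such listing can be efficient, since Lee's extremal words have programs of size $O(\log|u|)$. Kapovich [15] recently proved that the special case of compressed primitivity is in NP, and in P for $n=2$, and asked whether it is in P in every rank.

Problem (b) is decidable by work of Sela [28] and Los [21]. Full irreducibility can be tested in time polynomial in $\|\phi\|$ [14]. As far as we know, no polynomial bound has been given for conjugacy when $n\ge3$, even in terms of $\|\phi\|$.

By a *system* we mean a finite sequence of finite tuples of elements of $F$, each tuple taken up to simultaneous conjugation. This covers tuples of cyclic words and, after adjusting by an inner automorphism, tuples of ordinary words.

**Theorem 1.1.** *There is a polynomial-time algorithm which, given two compressed systems $U$ and $V$, finds a compressed automorphism of $F$ carrying $U$ to $V$, or reports that there is none.*

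**Theorem 1.2.** *Let $\phi,\phi'$ be fully irreducible with $\|\phi\|,\|\phi'\|\le K$, where $K\ge2$. If $\psi_0\phi\psi_0^{-1}=\phi'$, then $\|\psi_0\phi^t\|\le K^C$ for some integer $t$.*

**Theorem 1.3.** *There is a polynomial-time algorithm which, given compressed representatives of $\phi,\phi'\in\operatorname{Out}F$ with $\phi$ fully irreducible, decides whether $\phi$ and $\phi'$ are conjugate, and finds a conjugator if they are.*

In particular, the time in Theorem 1.3 is polynomial in the word lengths of $\phi$ and $\phi'$. Theorem 1.2 is an analogue, for the Lipschitz metric, of the Masur–Minsky bound on conjugators of pseudo-Anosov classes [22]. The degrees of our polynomials depend on $n$. Full irreducibility is a hypothesis in Theorem 1.3, which the algorithm does not test.

Section 2 contains the lemmas needed for Theorem 1.1, and the theorems are proved in Sections 3–5. Several earlier ideas are used. Our reduction procedure is modelled on lattice basis reduction [19], and uses minimum cuts as in [25] and line patterns as in [6]. Lemma 2.1 is an equivariant form of facility location on trees (see [12]). Lemma 2.2 follows the treatment of normal curves in [26], and Lemma 2.5 adapts the study of crossing minimum cuts in [8]. Section 4 is a quantitative form of the principle, found in [1], that a basis cannot contain long pieces of both the attracting and the repelling lamination. Return words come from [9].

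We now give some definitions. A *marked graph* is a finite connected graph $G$ with a base vertex and an isomorphism $F\to\pi_1G$, recorded by compressed edge paths for the $x_i$. The ends of its universal cover $\tilde G$ form the boundary $\partial F$. *Loops* are cyclically reduced. A subgraph *carries* $g\ne1$ if it contains the loop of $g$.

Let $U$ be a finite family of nontrivial cyclic words. Its *lines* are the unordered pairs $\{g^{+\infty},g^{-\infty}\}$ with $g$ conjugate to a member of $U$. When counting lines, we replace the members of $U$ by their roots and remove repetitions up to inversion.

A *cut* is a nonempty proper clopen set $A\subset\partial F$. It *splits* a set that meets both $A$ and $A^c$. Its *weight* $\mu(A)$ is the number of lines that it splits. If $c(A,B)$ denotes the number of lines joining disjoint sets $A$ and $B$, then all clopen sets satisfy
$$\mu(A\cap B)+\mu(A\cup B)=\mu(A)+\mu(B)-2c(A\setminus B,B\setminus A).\tag{1.1}$$
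Two cuts *cross* if the four *corners* $A\cap B$, $A\setminus B$, $B\setminus A$, $(A\cup B)^c$ are nonempty.

The set of ends in front of an oriented edge of $\tilde G$ is the cut of that edge. Its weight is the number of times the loops of $U$ traverse the corresponding edge of $G$, and we call it the weight of that edge. A cut is *local* if it is a union of cuts of edges leaving one vertex. The edges crossed by a cut form a finite subtree, and a cut that crosses no edge is local.

**Definition 1.4.** For an integer $t$, let $E_t$ be the set of all $g\ne1$ such that every cut splitting $\{g^{\pm\infty}\}$ has weight greater than $t$. Let $E_t(G)$ be the set of all $g\ne1$ whose loop traverses only edges of weight greater than $t$. Then $E_t\subseteq E_t(G)$, and we call $G$ *optimal* if equality holds for all $t$.

**Example 1.5.** For $u=x_1^2x_2^\ell$ with $\ell\ge3$, the rose is optimal. The set $E_t$ is $F\setminus\{1\}$ for $t<2$, consists of the conjugates of nontrivial powers of $x_2$ for $2\le t<\ell$, and is empty for $t\ge\ell$. The many minimal words $x_1x_2^kx_1x_2^{\ell-k}$ arise by sliding an end of the light edge around the heavy one.

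## 2. Preliminary Lemmas

We use the following known facts.

**(F1)** [13, 20, 27] The following can be computed from compressed words in polynomial time: lengths, counts of two-letter factors, factors, substitutions, free and cyclic reductions, longest common prefixes, least periods, roots, first occurrences of one word in another, and simultaneous conjugators.

Mark the point between $Z'$ and $Z''$ in one occurrence of each variable $Z^{\pm1}$. Every factor of length at least 2 has an occurrence straddling one of these *special positions*. In particular, the distinct maximal factors over a given set of letters can be listed in polynomial time.

**(F2)** [24] Given word equations and the lengths of all unknowns in binary, one can decide solvability and compute the lexicographically least solution, in compressed form, in polynomial time.

**(F3)** The set of elements carried by a subgraph of a marked graph is called a *free factor system*. The intersection of two such systems is another [4, §2.6]. A strictly decreasing chain of them has at most $2n$ terms, since the sum of $2\operatorname{rank}-1$ over the nontrivial factors drops at each step.

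**(F4)** [11, Theorem 1.5] A strictly decreasing chain of stabilizers of systems in $\operatorname{Out}F$ has at most $C$ terms.

**(F5)** [17] There is a word $v$ in three variables such that, in a free group, $v(g_1,g_2,g_3)=1$ exactly when the $g_i$ commute, and two triples with the same nontrivial value of $v$ are simultaneously conjugate.

Let $G^+$ be a subgraph of $G$ containing all vertices. The ends of the edges outside $G^+$ are called *feet*. A *slide over $G^+$* moves each foot along an edge path in $G^+$. An *arc* is a maximal subpath in $G^+$, possibly trivial, of a loop of $U$ that leaves $G^+$; it joins two feet. A slide prolongs and tightens the arcs, and preserves the weights of the edges outside $G^+$. Let $\Gamma$ be the graph whose vertices are the feet and whose edges are the distinct arcs.

**Lemma 2.1.** *Suppose that $G$ has at most $C$ edges and that the loops of $U$ have total length $L$. In polynomial time one can find a slide over $G^+$, along paths of length at most $CL$, that minimizes the weights of all edges of $G^+$ simultaneously.*

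*Proof.* A slide is a choice $p$ of a vertex, for each foot, in the universal cover of its component of $G^+$. Let $f_e(p)$ be the total length of the arcs inside the edge $e$, counted with multiplicity, and put $f=\sum f_e$.

We first show that a minimizer $q$ of $f$ minimizes every $f_e$. Allow the feet to lie inside edges. Orient the edges, and round each foot to the initial or terminal vertex according as its coordinate is below or above a threshold. Then $f(p)$ is the average of the rounded values over all thresholds, so $q$ still minimizes $f$. Near $q$, the function $f_e$ depends only on the displacements into $e$, and these affect no other $f_{e'}$. Hence $q$ is a local minimum of each $f_e$, and so of $f_e+\varepsilon f$. This last function is a sum of distances for a suitable metric on the trees, so it is convex and $q$ is a global minimum. Now let $\varepsilon\to0$.

It remains to list polynomially many slides that include a minimizer of $f$. Group the feet into *clusters* connected by arcs of length zero, and take a minimizer with the fewest clusters. A *direction* of a cluster is the first edge of a nontrivial arc leaving it. A cluster is *exceptional* if it is a whole component of $\Gamma$ whose closed paths generate a cyclic group.

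With the other clusters fixed, $f$ is a proper function of the position of a nonexceptional cluster. Such a cluster has at least two directions, as otherwise moving it would decrease $f$. If it has exactly two, they are used equally often, and a step in either direction gives another minimizer. No clusters merge, so the directions of the other clusters are unchanged. Continuing without backtracking, we reach a position with at least three directions. So we may assume that every nonexceptional cluster has at least three.

Each such direction extends to a reduced ray: on arriving at a cluster, leave it in a different direction, by one of two exits fixed in advance. The ray comes from a path $\alpha\beta^\infty$ in $\Gamma$ with $|\alpha|,|\beta|\le C$, and its end does not depend on the slide. Thus each foot of the cluster lies at the centre of three such ends. The path along which it slides is therefore the longest common prefix of the rays from its original position to two of them.

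An exceptional cluster may be placed anywhere on the axis of its cyclic group, or anywhere at all if the group is trivial. We place one of its feet at the nearest such point, which is given by the common prefix of $\beta^\infty$ and $\bar\beta^\infty$ in the nontrivial case. The other feet are then determined by paths of bounded length in $\Gamma$.

These common prefixes have length at most $CL$ by the Fine–Wilf theorem. So each of the boundedly many feet has polynomially many candidate paths, and we try all combinations. ∎

The next lemma prevents the descriptions from growing under repeated slides.

**Lemma 2.2.** *Let $U$ be given by $m$ rules, and let the marking paths of $G$ have length at most $M$. In polynomial time one can compute a marked graph $G''$ with $E_t(G'')\subseteq E_t(G)$ for all $t$, whose marking paths have length at most $M$, and whose description has size polynomial in $m$ and $\log M$.*

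*Proof.* For each letter or variable $Z$, let $\hat Z$ be the reduced closed path representing it. A rule $Z=Z'Z''$ gives factorizations
$$\hat Z'=\alpha\gamma,\qquad \hat Z''=\bar\gamma\beta,\qquad \hat Z=\alpha\beta.$$
A member of $U$ gives $\hat Z=\gamma\alpha\bar\gamma$ with $\alpha$ a loop. In the wedge of the paths $\hat Z$, identify the two copies of each repeated piece, and call the quotient $G'$.

These identifications are Stallings folds. So $\pi_1G'$ is generated by the $\hat Z$, hence by the $\hat x_i$, and $G'\to G$ is a homotopy equivalence. The loops of $U$ in $G'$ map onto those in $G$ without cancellation. Hence no edge of $G'$ is heavier than its image, and $E_t(G')\subseteq E_t(G)$.

Regard the factorizations and their mirror images as word equations, whose unknowns are the paths, the pieces and their reverses. The oriented edges of $G'$ are the classes of positions that these equations identify. Mark each edge that occurs as the first letter of an unknown.

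If an oriented edge never occurs in this way, every identification involving its initial point also identifies the preceding edges. Its initial vertex then has valence two and is not the base vertex. So every maximal unbranched path of $G'$ contains a marked edge, and collapsing the unmarked edges gives a marked graph $G''$ with $E_t(G'')=E_t(G')$.

By (F2) we can tell which marked positions are equivalent, by prescribing a constant at one of them. Prescribe distinct constants for the distinct marked oriented edges, and let a blank be the least letter. Deleting the blanks from the least solution gives the marking paths of $G''$. They determine its vertices as well: since they generate $\pi_1G''$, ends of edges are glued only as these paths require. The input to (F2) has size polynomial in $m$ and $\log M$, and therefore so has the output. ∎

Number the edges $e_1,\dots,e_k$ of $G$ by nondecreasing weight, and let $G_j$ consist of all vertices and $e_j,\dots,e_k$. If no loop in $G_j$ traverses $e_j$, collapse $e_j$. This preserves the other weights and all sets $E_t(G)$. When no such edge remains, $G$ is *pruned*. Then $k<2n$ by (F3), and every edge of $G_j$ lies on a loop in $G_j$.

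**Lemma 2.3.** *A pruned optimal marked graph for $U$ can be computed in polynomial time.*

*Proof.* Start with the rose, in which $U$ has total length $L$. A *round* takes a pruned graph $G$, with weights $b_1\le\dots\le b_k$, through three steps.

1. For $j=2,\dots,k$ in turn, slide over $G_j$ as in Lemma 2.1. Call the result $\hat G$.
2. Replace each vertex of $\hat G$ by a Gomory–Hu tree [10] of its weighted Whitehead graph. Afterwards, a loop making a given turn traverses a new edge whose weight is the minimum weight of a local cut separating the two sides of that turn.
3. Apply Lemma 2.2 and prune. Call the result $G^*$.

Step 1 increases no weight and preserves the systems carried by the $G_j$. Hence $E_t(G^*)\subseteq E_t(G)$ for all $t$. Moreover,

(∗) *no slide over $\hat G_j$ decreases the weight of $e_j$.*

Indeed, this holds just after the slide over $G_j$. It is a property of the tree obtained by collapsing the preimage of $G_{j+1}$, and later slides do not change that tree.

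Suppose that $G$ is not optimal, and let $\nu$ be the least integer with $E_\nu(G)\ne E_\nu$. Call $e_j$ *heavy* if $b_j>\nu$. Note that a cut which splits the boundary of a subgroup splits $\{g^{\pm\infty}\}$ for some element $g$ of it.

**Claim.** *There are a heavy edge $e_j$ and a local cut $B$ of $\hat G$ such that $2\mu(B)\le b_j+\nu$ and $B$ splits $\{g^{\pm\infty}\}$ for some $g$ carried by $G_j$.*

Work in the universal cover of $\hat G$. Some cut $A$ with $\mu(A)\le\nu$ splits $\partial Y$ for a component $Y$ of the preimage of the heavy subgraph. Choose such an $A$ crossing as few edges as possible. If it crosses none, take $B=A$ and the first heavy edge.

Otherwise, two extremal vertices of the crossed subtree give disjoint edge cuts, each of which $A$ divides into two local cuts. A line joining the two parts of either edge cut is split by $A$. So one of them, $H=B\sqcup B'$, has $2c(B,B')\le\nu$, and
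$$\mu(B)+\mu(B')\le\mu(H)+\nu.\tag{2.1}$$
Let $H$ be the cut of a lift of $e_j$, and let $Y_j$ be the component of the preimage of $\hat G_j$ containing this lift. Then $H$ splits $\partial Y_j$. After complementing $A$ if necessary, we may assume that $B=A\cap H$ meets $\partial Y_j$.

If $e_j$ is heavy and $B'$ also meets $\partial Y_j$, the lighter of $B$ and $B'$ proves the Claim. In the two remaining cases we have $\mu(B)\ge\mu(H)$:

- If $e_j$ is not heavy, the elements carried by $G_j$ lie in $E_{b_j-1}(G)=E_{b_j-1}$. So $\mu(B)\ge b_j\ge\mu(H)$.
- If $B'$ misses $\partial Y_j$, it is a union of cuts of edges preceding $e_j$. Sliding their feet back across $e_j$ replaces $H$ by $B$, and (∗) applies.

Now (2.1) gives $\mu(B')\le\nu$, and (1.1) gives $\mu(A\cup B')=\mu(A\cup H)\le\nu$. The cut $A\cup H$ crosses fewer edges than $A$, so it does not split $\partial Y$. Then $B'$ splits $\partial Y$. Since $B'$ crosses no edge, this contradicts the choice of $A$. The Claim follows.

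By Step 2, the element $g$ of the Claim lies in $E_t(G)\setminus E_t(G^*)$ whenever $\lfloor(b_j+\nu)/2\rfloor\le t<b_j$. This range contains a number of the form $\nu+2^i-1$ with $i\ge0$. Since $E_L(G)$ is empty, all $b_j$ are at most $L$. By (F3), $\nu$ must therefore increase after at most $2n(1+\log_2L)$ rounds.

So the process reaches an optimal graph, and each $E_t$ is a free factor system. Each value of $\nu$ satisfies $E_\nu\ne E_{\nu-1}$, so fewer than $2n$ values occur. Thus $C\log(2L)$ rounds suffice.

A round multiplies the lengths of the marking paths by at most $(2L)^C$. By Lemma 2.2, every round therefore starts from a description of polynomial size. ∎

**Lemma 2.4.** *A compressed automorphism $\Theta$ can be inverted in polynomial time.*

*Proof.* Let $\mathcal W$ be the set of cyclic words of length one or two, and apply Lemma 2.3 to $\Theta(\mathcal W)$. Here $E_C$ is empty, so all edges have weight at most $C$. Collapsing a maximal tree gives an automorphism $\Xi$ such that $\Xi\Theta(\mathcal W)$ has bounded length. Only finitely many outer automorphisms have this property. By (F1) we can write $\Xi\Theta$ as an inner automorphism times a member of a fixed finite list, and this gives $\Theta^{-1}$. ∎

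For the rest of this section and the next, $G$ is pruned and optimal. Its least edge weight $\lambda$ is the least weight of any cut. Cuts of weight $\lambda$ are called *lightest*, and a lightest cut is *isolated* if it crosses no lightest cut.

Let $G^+$ consist of the vertices and the edges of weight greater than $\lambda$. Each component $Y$ of its preimage is a point or a tree without leaves. The cuts of the edges leaving $Y$ are the *branches* of $Y$, and they partition $\partial F\setminus\partial Y$. By optimality, no lightest cut splits $\partial Y$.

**Lemma 2.5.** *If $\lambda>0$ and no lightest cut is isolated, then $\lambda=2$.*

*Proof.* By (1.1), the corners of two crossing lightest cuts are lightest, and no line joins opposite corners. So every lightest cut $B$ has a *decomposition* $B=P\sqcup P'$ into lightest cuts. Of the $\lambda$ lines split by $B$, half end in $P$ and half in $P'$. Call these halves the *bundles* of $B$.

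The bundles do not depend on the decomposition. For let $B=R\sqcup R'$ be another, and let a line join $B^c$ to $P\cap R$. Then $P$ and $R$ do not cross, so one contains the other, and they define the same bundle. Using a cut that crosses $B$, we see that $B$ and $B^c$ have the same bundles. Consequently, if three lightest cuts partition $\partial F$, the lines joining two of them form a bundle of both.

Fix $Y$. Let $D$ be a lightest cut that is not a branch and splits no branch. We claim that $D$ has a decomposition whose parts split no branch. Suppose that a branch $H$ meets both parts of $D=P\sqcup P'$, where $P'\not\subseteq H$. Then $P\cup H$ and $P'\setminus H$ form a decomposition splitting fewer branches. As only finitely many branches are split, the claim follows.

By induction, a lightest finite union of branches is a chain in which consecutive branches share a bundle, and its own bundles are the two left over.

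It follows that each bundle of a branch is shared with another branch of $Y$. If $Y$ is a point, apply the last statement to the complement of the branch. If $Y$ is infinite, decompose the complement of a finite chain. One part misses $\partial Y$, so it is a finite union of branches and extends the chain. Every branch thus lies in an infinite chain. The stabilizer of $Y$ acts freely on the branches with finitely many orbits, so a maximal infinite chain is periodic, and hence infinite in both directions.

The lines of a bundle therefore pass through the same bi-infinite sequence of lightest edges of $\tilde G$. They coincide, and so $\lambda/2=1$. ∎

## 3. Proof of Theorem 1.1

We use induction on $n$, rank one being trivial. An automorphism carrying $U$ to $V$ is called a *solution*. By Lemma 2.4, it is enough to find the corresponding homotopy equivalence between marked graphs.

First we reduce to cyclic words. Check that trivial entries, and commuting pairs within a tuple, occur in the same places in $U$ and $V$, and delete the trivial entries. A commuting tuple may be replaced by its entries as separate cyclic words, because commuting conjugate elements of $F$ are equal. A tuple $(g_1,\dots,g_k)$ in which, say, $g_1$ and $g_2$ do not commute may be replaced by the cyclic words $v(g_1,g_2,g_i)$. This follows from (F5), since $\langle g_1,g_2\rangle$ has trivial centralizer. Neither replacement changes the set of solutions.

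Compute pruned optimal graphs $G$ for $U$ and $G'$ for $V$. We may assume that they have the same $\lambda$. A solution maps the system $E_\lambda$ of $U$ to that of $V$. The components of $G^+$ have rank less than $n$.

**Case 1: $\lambda=0$.** Every member of $U$ is carried by $G^+$. A solution matches the nontrivial components of $G^+$ and $G'^+$, and induces isomorphisms of their groups that match the words. Conversely, such isomorphisms extend to $F$. We try every matching and apply the induction hypothesis.

**Case 2: $\lambda=2$.** Each lightest edge is traversed exactly twice, so the arcs, counted with multiplicity, join the feet into circles. Each circle defines a closed path $c$ in $G^+$.

If $c$ is null-homotopic, the circle lifts to a finite set of branches whose union has weight zero. This union must be $\partial F$. So the circle is the only one at a component of $G^+$ that is a single vertex, and we replace that vertex by a disc. For every other circle, glue an annulus to $G^+$ along $c$. Replace each lightest edge by a band attached to the free boundaries of these discs and annuli, so that its sides join the arcs as the loops of $U$ do.

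The discs, annuli and bands form a compact surface $Q$, and the resulting space is homotopy equivalent to $G$. Thus $F$ is the fundamental group of a bipartite graph of groups with edge groups $\langle c\rangle$. Its vertices are the components of $Q$ and the nontrivial components of $G^+$. The free boundary curves of $Q$ are the roots of the members of $U$ not carried by $G^+$.

The Bass–Serre tree of this splitting depends only on the lines of $U$. Indeed, the sets $\partial Y$ for infinite $Y$ are determined by $E_2$. A branch cannot be divided into two cuts joined by no line, since their weights would sum to 2. So the edges of the tree at $Y$ correspond to the parts of the finest partition of $\partial F\setminus\partial Y$ into open sets splitting no line. Every surface vertex has a free boundary line. Two such lines belong to the same surface vertex exactly when they lie in the same part for every $Y$. This vertex is adjacent to $Y$ exactly when they lie in the same part as $\partial Y$ for every $Y'\ne Y$.

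Hence a solution induces an isomorphism of the two graphs of groups. Try every isomorphism of the underlying bipartite graphs and every choice of signs for the edge groups. At each vertex we need an isomorphism that matches, up to conjugacy, the signed edge generators and the words assigned to that vertex.

At components of $G^+$ this is decided by induction. At surface vertices we compare exponents and consult a finite table, since $Q$ has a bounded number of cells. Any such vertex isomorphisms, together with the conjugators supplied by (F1), combine into a solution.

**Case 3: $\lambda\ne0,2$.** By Lemma 2.5 there is an isolated cut, and a solution maps isolated cuts to isolated cuts. We first list polynomially many cuts that include all isolated ones, up to translation.

An isolated cut $A$ crosses no lightest edge, so for some $Y$ it splits no branch of $Y$. After complementation, it is a finite union of branches. These branches are connected to one another by lines, since otherwise a part of $A$ would be lighter than $A$. They lie in distinct orbits, since otherwise a translate of $A$ would cross $A$.

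So $A$ is described by a subtree of $\Gamma$, and there are polynomially many subtrees. Slide the feet along this subtree to a common vertex, and pull them away along a new edge. This gives a marked graph in which $A$ is the cut of an edge.

It now suffices to treat marked graphs $G_1,G_1'$ with oriented edges $e,e'$, each traversed by some loop, and to look for a solution that matches the corresponding one-edge splittings. Remove an open subinterval of $e$, leaving a graph $\Delta$ with two endpoints $p,q$. Define $(\Delta',p',q')$ in the same way. The automorphisms in question are those induced by homotopy equivalences $(\Delta,p,q)\to(\Delta',p',q')$, which we call *admissible*.

The *pieces* of $U$ are its loops that lie in $\Delta$ and the maximal subpaths in $\Delta$ of its other loops. They can be listed by (F1), and an admissible solution maps pieces to pieces.

There is a set $S$ of at most $C$ pieces such that an admissible self-map fixing $S$ fixes every piece. To see this, attach new loops $y$ at $p$ and $z$ at $q$ in $G_1$, and extend admissible self-maps by the identity. A path $\sigma$ from $p$ to $q$ is fixed exactly when the conjugacy class of $y\sigma z\bar\sigma$ is fixed. Closed paths $\sigma$ at $p$ or $q$ are detected in the same way by $y\sigma$ or $z\sigma$. Now apply (F4) in rank $n+2$.

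We try every set of at most $C$ pieces and every assignment of pieces of $V$ to them, and look for an admissible map realizing the assignment.

- If the set contains a path between $p$ and $q$, use it and its prescribed image to turn all the paths into closed paths at $p$. We then need an isomorphism $\pi_1(\Delta,p)\to\pi_1(\Delta',p')$ with prescribed values on one tuple and on some conjugacy classes.
- Otherwise the closed paths at $p$ and those at $q$ form two tuples. We need to match each of them only up to simultaneous conjugation, since the conjugators can be absorbed by dragging $p$ and $q$.

In both situations the components of $\Delta$ have rank less than $n$, so the induction hypothesis applies. We test whether each map found carries $U$ to $V$.

If an admissible solution $h$ exists, one trial yields a map $h_1$ agreeing with $h$ on $S$. Then $h^{-1}h_1$ fixes all pieces, so $h_1$ is a solution.

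Each case makes polynomially many calls of polynomial size in smaller rank. This completes the induction. ∎

## 4. Proof of Theorem 1.2

By [5], $\phi$ has a train track representative on a graph $G$ with at most $3n-3$ edges and no vertex of valence one. Its transition matrix is primitive. Recall that a path is *legal* if all its iterated images are reduced.

For a suitable $q$ depending only on $n$, the power $\theta=\phi^q$ is thus represented by a train track map $f:G\to G$ with two further properties. The image of each edge traverses every edge, and the image of some oriented edge $e$ traverses $e$ positively at least five times. Put $w_j=f^j(e)$, so that $w_{j+1}$ contains five disjoint copies of $w_j$. Lengths count edges.

Let $\kappa$ be the greatest length of the image of an edge, and let $\rho$ be the Perron–Frobenius eigenvalue. Then $2\le\rho\le K^q$. The entries of a positive integer matrix are at most $\rho^2$, so
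$$\kappa\le3n\rho^2\le K^C,\qquad \rho^{\,j}\le|w_{j+1}|\le\kappa|w_j|.\tag{4.1}$$
The number $B=3n\kappa$ is a bounded cancellation constant for $f$.

Call a path *long* if it has more than $2B$ edges. Suppose that an axis contains a legal path $\sigma$ with $B$ further legal edges on each side. Then its tightened image contains $f(\sigma)$ with the same margin, since $f$ at least doubles legal lengths. So a long legal subpath gives rise to $w_{k-1}$ or its reverse after $k$ iterations.

**Lemma 4.1.** *The least period of $w_j$ exceeds $|w_{j-1}|/2$.*

*Proof.* Suppose that the least period is $p\le|w_{j-1}|/2$. Then $w_{j-1}$ begins with $g^2$, where $g$ is a legal loop of length $p$ that is not a proper power. The path $f(g)^2$ lies in $w_j$, so it has periods $p$ and $|f(g)|>p$. By the Fine–Wilf theorem $f(g)$ is a proper power. This is impossible, because $f$ is a homotopy equivalence. ∎

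**Lemma 4.2.** *No proper free factor system $\mathcal F$ contains $g,\theta(g),\dots,\theta^{2n}(g)$ for any $g\ne1$.*

*Proof.* Otherwise, by (F3), the nonempty systems $\mathcal F_k=\bigcap_{i\le k}\theta^{-i}\mathcal F$ satisfy $\mathcal F_k=\mathcal F_{k+1}$ for some $k<2n$. Then $\theta\mathcal F_k\subseteq\mathcal F_k$, and (F3) forces equality. This contradicts full irreducibility. ∎

**Lemma 4.3.** *Let $H$ be a graph with $s$ edges and no vertex of valence one, and let $H\to G$ be a homotopy equivalence taking edges to edges. Let $E$ be an unbranched path in $H$. Let $\sigma_0,\dots,\sigma_{2n}$ be segments of $\tilde G$ with $\sigma_{i+1}\subseteq\tilde f(\sigma_i)$, each divided into at most $P$ parts whose projections lift to $H$. If*
$$|\sigma_{2n}|>(2sP\kappa)^{2n+1},$$
*then one of the lifted parts contains a path $\delta\epsilon$, where $\delta$ is a loop traversing $E$ and $\epsilon$ is the first edge of $\delta$.*

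*Proof.* For each edge of $\sigma_{i+1}$, choose a *parent* edge of $\sigma_i$ whose image contains it. An edge of $\sigma_{2n}$ then has an ancestor in every $\sigma_i$. For each ancestor record its part, the oriented edge of $H$ to which it lifts, and its position in the image of its parent.

Two different edges of $\sigma_{2n}$ have the same record. If $g\ne1$ translates one of their ancestors in $\sigma_0$ to the other, then the $i$-th image of $g$ under the automorphism defined by $\tilde f$ does the same in $\sigma_i$. The path between the two ancestors in $\sigma_i$ therefore lifts to a loop in $H$ representing $\theta^i(g)^{\pm1}$. By Lemma 4.2, these loops cannot all avoid $E$. ∎

Let $R$ be the rose. We identify outer automorphisms with homotopy classes of self-equivalences of $R$.

**Proposition 4.4.** *Let $h_0:R\to G$ be a homotopy equivalence with $fh_0\simeq h_0\theta$. For some $t$, the map $h_0\theta^t$ is homotopic to a map sending each edge to a path of length at most $K^C$.*

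*Proof.* Let $\mathcal W$ be as in Lemma 2.4. For $\alpha\in\mathcal W$, let $\gamma_t(\alpha)$ be the loop representing $h_0\theta^t(\alpha)$. It suffices to bound the lengths of these loops for one $t$. Indeed, the axes of the $x_i$ are then pairwise close, so some vertex is close to all of them.

Represent $h_0\theta^t$ by a map $h_t$ with reduced edge images, whose base point lies on the axis of $x_1$. The bridge between the axes of $x_1$ and $x_i$ lies on the axis of $x_1x_i$. So each path $h_t(x_i)$ is a concatenation of at most five subpaths of axes of the $\gamma_t(\alpha)$.

As $t\to+\infty$, some $\gamma_t(\alpha)$ has unbounded length, while its number of illegal turns does not increase. So its axis eventually contains a long legal subpath. For very negative $t$ no such subpath occurs, because it would make $\gamma_0(\alpha)$ too long. Let $t_0$ be the least $t$ at which one occurs, and put $t_1=t_0+k$, where $k\le C$ is chosen below.

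Put $s=3n(4B+2)$. If the paths $h_{t_1}(x_i)$ have total length less than $s$, we are done. Otherwise fold their wedge onto $G$, one edge at a time, and stop at a graph $H$ with $s$ edges. Every vertex has two edges with different images in $G$, so $H$ has no vertex of valence one. It therefore contains an unbranched path $E$ of length at least $4B+2$. All the paths $h_{t_1}(x_i)$ lift to $H$.

The axis of some $\gamma_{t_1}(\alpha)$ contains $w_{k-1}$ or its reverse. By Lemma 4.1, $w_{k-3}$ is shorter than this loop. The loop consists of at most two subpaths of the $h_{t_1}(x_i)^{\pm1}$. So $w_{k-3}$, and with it every earlier $w_j$, is divided into at most three parts that lift to $H$.

By (4.1), we can choose $k\le C$ so that Lemma 4.3 applies to $w_{k-3-2n},\dots,w_{k-3}$ with $P=3$. It shows that the image of $E$ in $G$ is legal.

Now take any $\alpha\in\mathcal W$. Choose a period $\sigma_i$ of the axis of $\gamma_{t_1+i}(\alpha)$, for $0\le i\le2n$, with $\sigma_{i+1}\subseteq\tilde f(\sigma_i)$. This loop is obtained by tightening $h_{t_1}(\theta^i\alpha)$, and also by tightening $h_{t_0-1}(\theta^{k+1+i}\alpha)$. Both words in parentheses have length at most $K^C$.

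Combining the two subdivisions, we divide $\sigma_i$ into $P\le K^C$ parts, each of which lifts to $H$ and contains no long legal subpath. No such part contains half of $E$. Lemma 4.3 gives
$$|\gamma_{t_1+2n}(\alpha)|\le(2sP\kappa)^{2n+1}\le K^C.\qquad\text{∎}$$

To prove Theorem 1.2, apply the proposition to $(\phi,h_0)$ and to $(\phi',h_0\psi_0^{-1})$, with the same map $f$. We obtain
$$h\simeq h_0\theta^t\qquad\text{and}\qquad h'\simeq h_0\theta^{t'}\psi_0^{-1},$$
both with edge images of length at most $K^C$. By [2], $\|\chi^{-1}\|\le(2\|\chi\|)^C$ for all $\chi\in\operatorname{Out}F$. So $h$ and $h'$ have homotopy inverses with the same kind of bound. Hence $\psi=h'^{-1}h=\psi_0\theta^{t-t'}$ has norm at most $K^C$. ∎

## 5. Proof of Theorem 1.3

We shall extract from large powers of $\phi$ and $\phi'$ two short lists of pairs of elements, such that a conjugator carries a member of one list to a member of the other. Theorem 1.1 will then recover the conjugator.

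A *return word* of a factor $u$ of a word $z$ is the part of $z$ from the start of one occurrence of $u$ to the start of the next. When $z$ is reduced, two different return words of $u$ do not commute. Otherwise they would be positive powers of one word $y$, the word $u$ would be a prefix of $y^\infty$, and both would equal $y$.

Call $u$ *sparse* if $|u|\ge4$ and its least period exceeds $|u|/4$.

**Lemma 5.1.** *From a compressed word $z$ one can compute in polynomial time a list of pairs of words such that every pair of return words of a sparse factor of $z$ is simultaneously conjugate to a listed pair.*

*Proof.* Count the two ends of $z$ among the special positions. For each special position $c$ and each power of two $d\le|z|$, consider the factors of length at least $2d$ whose endpoints have the form $c+id$ with $|i|\le8$.

If such a factor has no period at most $d$, call it a *core* of scale $d$. Otherwise extend it to the left, or to the right, until its least period first fails. Call these extensions cores if they have length less than $8d$. By the Fine–Wilf theorem they have no period at most $d$ either.

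A sparse factor $u$ with $4d\le|u|<8d$ has an occurrence straddling a special position, and it has no period at most $d$. So it contains a core $y$ of scale $d$.

A *context* of $y$ is the extension of an occurrence of $y$ by $8d$ letters on each side, truncated at the ends of $z$. Each context has an occurrence meeting a special position, and occurrences of $y$ are more than $d$ apart. So there are polynomially many contexts, and they can be listed.

Fix a copy of $y$ in $u$, and let $\hat u$ be the largest common part, around $y$, of all contexts that contain $u$ in this place. It is determined by three contexts: one for reference, one diverging first on the left, and one diverging first on the right. Thus we can list polynomially many words that include every $\hat u$. Each occurrence of $u$ extends to one of $\hat u$, so their return words are simultaneously conjugate.

Finally, a factor spanning two consecutive occurrences of $\hat u$ has a copy straddling a special position $c$. The two occurrences in this copy are among the boundedly many that meet $c$ and the nearest one on each side. So all return words of $\hat u$ can be listed by (F1). ∎

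**The algorithm.** Let $\Phi,\Phi'$ be the given automorphisms, and let $K\ge2$ bound the lengths of the images of the letters. Put $N=C\lceil\log_2K\rceil$ for a sufficiently large $C$.

Apply Lemma 5.1 to the concatenation of the reduced words $\Phi^{qN}(x_i)^{\pm1}$, separated by a dummy letter, and discard the pairs that involve this letter. Call the list $\mathcal L$, and define $\mathcal L'$ from $\Phi'$ in the same way.

For every $(a,b)\in\mathcal L$ and $(a',b')\in\mathcal L'$, apply Theorem 1.1 to the systems
$$\bigl((\Phi^ia,\Phi^ib)\bigr)_{0\le i\le C}\quad\text{and}\quad\bigl((\Phi'^ia',\Phi'^ib')\bigr)_{0\le i\le C}.\tag{5.1}$$
Test whether the automorphism returned conjugates $\phi$ to $\phi'$. Report that they are not conjugate if no test succeeds.

All of this takes polynomial time, and a positive answer is correct. Suppose now that $\phi$ and $\phi'$ are conjugate, and take $h$, $h'$ and $\psi$ from Section 4. We show that the algorithm finds $\psi$.

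**Step 1: comparing trees.** Let $F$ act on $\tilde G$ through $h$. Let $T$ be the Cayley tree, with either the standard action or the action twisted by $\psi$. For both choices, the bounds on $h$, $h'$ and their inverses give a continuous equivariant quasi-isometry $\pi:\tilde G\to T$, sending vertices to vertices, with constants at most $K^C$. The image of a segment lies within some distance $D_0\le K^C$ of the segment joining the images of its endpoints.

For an oriented segment $I=[y,y']$, let $I^T$ be $[\pi y,\pi y']$ with $D_0$ edges removed at each end. For a line $J$, let $J^T$ be the line with the same ends. There is $D\le K^C$ such that, writing $I^-$ for $I$ with $D$ edges removed at each end,
$$I\subseteq J^-\ \Longrightarrow\ I^T\subseteq J^T\ \Longrightarrow\ I^-\subseteq J.\tag{5.2}$$
This holds for all segments $I$ of length at least $K^C$, and inclusions respect orientations. For the first implication, the images of the endpoints of $I$ lie within $D_0$ of the geodesic joining those of $J$, and $\pi(I)$ is far from the ends of that geodesic. For the second, the endpoints of $I^T$ lie in $\pi(J)$, so those of $I$ lie within $K^C$ of $J$.

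**Step 2: a factor whose occurrences agree in all three trees.** Choose $j\le C\log_2K$ with $|w_{j-1}|\ge K^{C_1}$, where $C_1$ depends only on $n$ and is large compared with the constants above. Let $p$ be the least period of $w_j$, so that $p>|w_{j-1}|/2$ by Lemma 4.1.

Let $I_0$ be a lift of the prefix of $w_j$ of length $\min(|w_j|,2p)$. Its label also has least period $p$. Place $w_j$ as the middle copy in $w_{j+1}$, and extend $I_0$ inside $w_{j+1}$ to segments
$$I_0\subset I_1\subset\dots\subset I_r,\qquad I_{i+1}^-=I_i,\qquad r=4\kappa^6.$$
For large $C_1$ we have $rD\le p/2$. So this is possible, and $|I_r|\le3p$.

Let $J$ be a lift of $w_{j+5}$, and put $O_i=\{g\in F:gI_i\subseteq J\}$. These sets are nonempty and decreasing. Since occurrences of $I_0$ are at least $p$ apart, $|O_0|\le|w_{j+5}|/p\le2\kappa^6$. Hence $O_i=O_{i+2}$ for some $i$. Put $I=I_{i+1}$. By (5.2), for both choices of $T$,
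$$\{g:gI\subseteq J\}=\{g:gI^T\subseteq J^T\}.\tag{5.3}$$
The occurrences are at least $p$ apart, so they also come in the same order along $J$ and along $J^T$.

For consecutive occurrences $gI$ and $g'I$, call $g^{-1}g'$ a *return element*. There are two different return elements $a$ and $b$. Otherwise the part of $J$ from the first occurrence to the last would have a period at most $|w_{j+2}|$. This part contains a copy of $w_{j+4}$, whose least period exceeds $|w_{j+3}|/2>|w_{j+2}|$.

By (5.3), in each tree $T$ the pair $(a,b)$ is represented, up to simultaneous conjugation, by two return words of the label of $I^T$ in the label of $J^T$. In particular, $a$ and $b$ do not commute.

The label of $I^T$ is sparse. Otherwise $I^T$ lies on the axis of an element $g$ and contains two points $y$ and $g^4y$. Then $I_0$ lies on the axis of $g$ in $\tilde G$, by (5.2). The translation length of $g$ there is at most $(|I|+K^C)/4<p$, which contradicts the choice of $p$.

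**Step 3: the pair is listed.** The part of $f(e)$ from one copy of $e$ to the next is a legal loop $\gamma$ of length at most $\kappa$. It has length at most $K^C$ in $T$. So each period of the axis of $\theta^N(\gamma)$ in $T$ consists of at most $K^C$ factors of the words $\Phi^{qN}(x_i)^{\pm1}$, or of the words $\Phi'^{qN}(x_i)^{\pm1}$ for the twisted action.

In $\tilde G$, a period of this axis contains $w_N$. It therefore contains $5^{N-j-6}$ translates of $J$ that are at distance at least $|J|$ from each other and from the ends of the period. The corresponding translates of $J^T$ lie on the axis in $T$, and are disjoint modulo the period. By the choice of $N$, one of them lies within a single factor.

Lemma 5.1 now shows that $(a,b)$ is conjugate to a pair in $\mathcal L$, and that its image under $\psi$ is conjugate to a pair in $\mathcal L'$. For these two pairs, $\psi$ is a solution of (5.1).

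**Step 4: the solution is unique.** Let $M_k\le\operatorname{Out}F$ be the stabilizer of $((\Phi^ia,\Phi^ib))_{0\le i\le k}$. Then $M_{k+1}=M_k\cap\phi M_k\phi^{-1}$, so the sequence is constant after its first repetition. By (F4), $M=M_C$ fixes these pairs for all $i\ge0$.

The loop of $a$ is legal, and all its turns occur in $w_{j+5}$. So the lines that are weak limits of the loops $\theta^i(a)$ are exactly the leaves of the attracting lamination of $\phi$. Hence $M$ preserves this lamination. Its stabilizer is virtually cyclic [3, Theorem 2.14] and contains $\phi$, and no nontrivial power of $\phi$ fixes the conjugacy class of $a$. Therefore $M$ is finite.

Realize $\sigma\in M$ as an automorphism of a marked graph without vertices of valence one [7], subdivided so that no edge is inverted. For each $i$, some representative of $\sigma$ fixes $\Phi^i\langle a,b\rangle$ pointwise. A power of this representative is inner and fixes a noncyclic subgroup, so the representative has finite order.

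The corresponding lift of $\sigma$ to the universal cover therefore has a nonempty fixed subtree. This subtree is invariant under $\Phi^i(a)$, so it contains the axis of $\Phi^i(a)$. Thus the fixed subgraph of $\sigma$ carries every $\phi^i(a)$. By Lemma 4.2 it is the whole graph, and $\sigma=1$.

So $\psi$ is the only solution of (5.1) in $\operatorname{Out}F$, and the algorithm finds it. ∎

**Remark.** The proof shows that the algorithm finds an element of $\psi_0\langle\phi\rangle$ for every conjugator $\psi_0$. Taking $\phi'=\phi$, we obtain generators of the centralizer of a fully irreducible element in polynomial time.

## References

1. Y. Algom-Kfir, Strongly contracting geodesics in Outer space, *Geom. Topol.* **15** (2011), 2181–2233.
2. Y. Algom-Kfir and M. Bestvina, Asymmetry of Outer space, *Geom. Dedicata* **156** (2012), 81–92.
3. M. Bestvina, M. Feighn and M. Handel, Laminations, trees, and irreducible automorphisms of free groups, *Geom. Funct. Anal.* **7** (1997), 215–244.
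4. M. Bestvina, M. Feighn and M. Handel, The Tits alternative for Out($F_n$) I, *Ann. of Math.* **151** (2000), 517–623.
5. M. Bestvina and M. Handel, Train tracks and automorphisms of free groups, *Ann. of Math.* **135** (1992), 1–51.
6. C. H. Cashen and N. Macura, Line patterns in free groups, *Geom. Topol.* **15** (2011), 1419–1475.
7. M. Culler, Finite groups of outer automorphisms of a free group, *Contemp. Math.* **33** (1984), 197–207.
8. E. A. Dinitz, A. V. Karzanov and M. V. Lomonosov, On the structure of a family of minimal weighted cuts in a graph, in *Studies in Discrete Optimization*, Nauka, Moscow, 1976, 290–306.
9. F. Durand, A characterization of substitutive sequences using return words, *Discrete Math.* **179** (1998), 89–101.
10. R. E. Gomory and T. C. Hu, Multi-terminal network flows, *J. Soc. Indust. Appl. Math.* **9** (1961), 551–570.
11. V. Guirardel and G. Levitt, McCool groups of toral relatively hyperbolic groups and stabilizers of automorphisms, *Algebr. Geom. Topol.* **15** (2015); arXiv:1408.0418.
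12. H. Hirai, L-extendable functions and a proximity scaling algorithm for minimum cost multiflow problem, arXiv:1411.4444.
13. D. Holt, M. Lohrey and S. Schleimer, Compressed decision problems in hyperbolic groups, *Groups Geom. Dyn.* **18** (2024).
14. I. Kapovich, Detecting fully irreducible automorphisms: a polynomial time algorithm (with an appendix by M. C. Bell), *Exp. Math.* **28** (2019), 24–38.
15. I. Kapovich, Compressed primitivity problem in free groups, arXiv:2607.21499.
16. B. Khan, The structure of automorphic conjugacy in the free group of rank two, *Contemp. Math.* **349** (2004), 115–196.
17. D. Lee, On certain C-test words for free groups, *J. Algebra* **247** (2002), 509–540.
18. D. Lee, A tighter bound for the number of words of minimum length in an automorphic orbit, arXiv:math/0401269.
19. A. K. Lenstra, H. W. Lenstra and L. Lovász, Factoring polynomials with rational coefficients, *Math. Ann.* **261** (1982), 515–534.
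20. Y. Lifshits, Processing compressed texts: a tractability border, in *CPM 2007*, Lecture Notes in Comput. Sci. 4580, 228–240.
21. J. E. Los, On the conjugacy problem for automorphisms of free groups, *Topology* **35** (1996), 779–808.
22. H. A. Masur and Y. N. Minsky, Geometry of the complex of curves II, *Geom. Funct. Anal.* **10** (2000), 902–974.
23. A. G. Myasnikov and V. Shpilrain, Automorphic orbits in free groups, *J. Algebra* **269** (2003), 18–27.
24. W. Plandowski and W. Rytter, Application of Lempel–Ziv encodings to the solution of word equations, in *ICALP 1998*, Lecture Notes in Comput. Sci. 1443, 731–742.
25. A. Roig, E. Ventura and P. Weil, On the complexity of the Whitehead minimization problem, *Internat. J. Algebra Comput.* **17** (2007), 1611–1634.
26. M. Schaefer, E. Sedgwick and D. Štefankovič, Algorithms for normal curves and surfaces, in *COCOON 2002*, Lecture Notes in Comput. Sci. 2387, 370–380.
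27. S. Schleimer, Polynomial-time word problems, *Comment. Math. Helv.* **83** (2008), 741–765.
28. Z. Sela, The isomorphism problem for hyperbolic groups I, *Ann. of Math.* **141** (1995), 217–283.
29. V. Shpilrain, Automorphic orbits in free groups: recent progress, arXiv:2510.00889.
30. J. H. C. Whitehead, On equivalent sets of elements in a free group, *Ann. of Math.* **37** (1936), 782–800.
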